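\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=2.3cm]{geometry}

\title{Algebraic independence of $p$-adic $L$-functions of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\K}{\mathcal{K}}

\begin{document}
\maketitle

\begin{abstract}
Let $E_1,\dots,E_r$ be elliptic curves over $\Q$ with good ordinary reduction at an odd prime $p$. We prove that their $p$-adic $L$-functions are algebraically independent whenever their Frobenius fields at $p$ are distinct. For non-CM curves that are pairwise non-isogenous over $\Qb$, this covers a set of primes of density one. It follows that a nonzero polynomial in the central values $L(E_i,\chi,1)$, of any degree, vanishes for only finitely many characters $\chi$ of $p$-power conductor.
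\end{abstract}

\section{Introduction}

We study the algebraic relations between the cyclotomic $p$-adic $L$-functions $L_p(E,T)$ of elliptic curves over $\Q$. Rohrlich \cite{Roh} proved that these power series are nonzero, and Luo and Ramakrishnan \cite{LR} proved that those of two non-isogenous curves are not proportional. Our main result treats relations of any degree among any number of curves. We allow coefficients in the subfield $\K$ of $\C_p((T))$ generated over $\C_p$ by the ring
\[
A=\{F\in\Z_p[[T]] : F(\zeta-1)\in\Q(\zeta)\text{ for all }\zeta\in\mu_{p^\infty},\ \zeta\ne1\}.
\]
This field contains $T$, the series $(1+T)^c$ for all $c\in\Z_p$, and the Kubota--Leopoldt series (see Section 2).

\begin{thm}\label{main}
Let $E_1,\dots,E_r$ be elliptic curves over $\Q$ with good ordinary reduction at an odd prime $p$. The transcendence degree of
\[
\K\big(L_p(E_1,T),\dots,L_p(E_r,T)\big)
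\]
over $\K$ equals the number of distinct fields among the Frobenius fields $K_i=\Q\big(\sqrt{a_p(E_i)^2-4p}\,\big)$. In particular, if the $K_i$ are distinct, then the $L_p(E_i,T)$ are algebraically independent over $\C_p(T)$.
\end{thm}

Suppose that the $E_i$ have no complex multiplication and are pairwise non-isogenous over $\Qb$. The supersingular primes of each curve have density zero \cite{Ser}, and so do the primes at which two of the curves have the same Frobenius field \cite{KPR}. Hence the $p$-adic $L$-functions are algebraically independent for a set of primes $p$ of density one.

The lower bound in Theorem \ref{main} is a case of the following result on newforms, proved in Section 4. We call a newform $f$ \emph{totally ordinary} if its level is prime to $p$ and $a_p(f)$ is a unit at every prime above $p$. We write $\alpha(f)$ for the unit root of its Hecke polynomial at $p$, and $L_p(f,\psi,T)$ for the branch of its $p$-adic $L$-function attached to a character $\psi$ modulo $p$.

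\begin{thm}\label{forms}
Let $f_1,\dots,f_r$ be totally ordinary newforms of weights at least $2$, and let $\psi_1,\dots,\psi_r$ be characters modulo $p$. If $\alpha(f_1),\dots,\alpha(f_r)$ are multiplicatively independent, then the series $L_p(f_i,\psi_i,T)$ are algebraically independent over $\K$.
\end{thm}

In Section 6 we deduce a non-vanishing theorem for complex $L$-values. The case $r=1$, $P=X_1$ is Rohrlich's theorem, which is an input to the proof.

\begin{cor}\label{values}
Let $E_1,\dots,E_r$ be as in Theorem \ref{main}, with $K_1,\dots,K_r$ distinct, and let $P\in\C[X_1,\dots,X_r]$ be nonzero. For all but finitely many primitive Dirichlet characters $\chi$ of $p$-power conductor,
\[
P\big(L(E_1,\chi,1),\dots,L(E_r,\chi,1)\big)\ne0
\quad\text{and}\quad
P\big(|L(E_1,\chi,1)|,\dots,|L(E_r,\chi,1)|\big)\ne0 .
\]
\end{cor}

For two curves and constant coefficients, no condition on the Frobenius fields is needed.

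\begin{cor}\label{pair}
If $E_1,E_2$ are not isogenous over $\Q$ and have good ordinary reduction at an odd prime $p$, then $L_p(E_1,T)$ and $L_p(E_2,T)$ are algebraically independent over $\C_p$.
\end{cor}

The idea is as follows. At a character of conductor $p^n$, the value of $L_p(E,T)$ is $\alpha^{-n}$ times a cyclotomic number, where $\alpha$ is the unit root. An automorphism of $\Qb$ that replaces $\alpha$ by $p/\alpha$ turns these bounded values into values of $p$-adic size about $p^n$. We record the rate of growth under every automorphism in a function on $\mathrm{Gal}(\Qb/\Q)$, the \emph{slope}. It is defined in Section 3 for a class of series that we call \emph{arithmetic}, and there we prove that slopes grade all linear relations.

\begin{thm}\label{slopes}
Let $F_1,\dots,F_s$ be arithmetic series that are linearly dependent over $\C_p$, and suppose that no proper subfamily is linearly dependent. Then all the $F_j$ have the same slope.
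\end{thm}

The theorems of \cite{Roh, LR} come from first moments of twisted $L$-values, as do the recent uniform non-vanishing results of Pa\c{s}ol and \c{T}urca\c{s} \cite{PT}. Quadratic expressions in the $L$-values are reached by second moments, as in \cite{BFKMMS, BBMM}. For a relation of degree $d$ that method calls for a moment of $L$-functions of degree $2d$ to a single modulus, and we know of no asymptotic formula of this kind for $d\geq3$. We use no moment estimate beyond the results of \cite{Roh, LR}.

In related directions, Angl\`es and Ranieri \cite{AR} proved linear independence modulo $p$ for Kubota--Leopoldt series, and Yoshikawa \cite{Yos} treats the independence of complex Hasse--Weil $L$-functions as Dirichlet series. The effect of exchanging the two roots on the interpolation formula is familiar from critical slope $p$-adic $L$-functions \cite{PS}. The rigidity of Weil numbers in $p$-adic families was exploited, for a different purpose, by Hida \cite{Hid}.

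We do not decide algebraic independence over the smaller field $\C_p(T)$ when Frobenius fields coincide. The remark at the end of the paper gives a partial result in that case.

\section{Preliminaries}

Fix embeddings of $\Qb$ in $\C$ and in $\C_p$. Let $v$ be the valuation of $\C_p$ with $v(p)=1$, and put $G_\Q=\mathrm{Gal}(\Qb/\Q)$. Let $\Lambda$ be the ring of power series in $T$ whose coefficients are bounded and lie in some finite extension of $\Q_p$.

Put $Z=\mu_{p^\infty}\setminus\{1\}$. If $\zeta\in Z$ has order $p^{n-1}$, set $n(\zeta)=n$, and let $\chi_\zeta$ be the Dirichlet character of conductor $p^n$ and of $p$-power order with $\chi_\zeta(1+p)=\zeta$. For $F\in\Lambda$ we write
\[
F[\zeta]=F(\zeta-1).
\]
These values are $p$-adically bounded.

The ring $A$ contains $\int_{\Z_p}(1+T)^x\,d\mu(x)$ for every measure $\mu$ with values in $\Q\cap\Z_p$. Point masses give the series $(1+T)^c$. The Kubota--Leopoldt series, normalized so that $T=\zeta-1$ corresponds to $s=0$, are obtained from regularized Bernoulli measures by taking $\Qb$-linear combinations and dividing by the regularizing factor \cite[Chapter 12]{Was}. They therefore lie in $\K$.

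\begin{lem}\label{weier}
If $F\in\Lambda$ is nonzero, then $v(F[\zeta])$ tends to a finite limit as $n(\zeta)\to\infty$. In particular, a series in $\Lambda$ whose values tend to $0$ along an infinite sequence of distinct elements of $Z$ is zero.
\end{lem}

\begin{proof}
By Weierstrass preparation, $F=cUD$ with $c$ a nonzero constant, $U$ a unit with integral coefficients, and $D$ a distinguished polynomial. For large $n(\zeta)$ we get $v(F[\zeta])=v(c)+(\deg D)\,v(\zeta-1)$, and $v(\zeta-1)\to0$.
\end{proof}

\begin{lem}\label{top}
Let $F_1,\dots,F_s\in\Lambda$ and $\delta_1,\dots,\delta_s\in\Qb^\times$ satisfy
\[
\sum_{j=1}^s\delta_j^{\,n(\zeta)}F_j[\zeta]=0\qquad\text{for all }\zeta\in Z .
\]
Let $J$ be the set of $j$ for which $v(\delta_j)$ is minimal. Then $\sum_{j\in J}F_j=0$.
\end{lem}

\begin{proof}
After dividing all the $\delta_j$ by one of minimal valuation, we may assume that $\delta_j$ is a unit for $j\in J$ and has positive valuation otherwise. The unit group of a finite extension of $\Q_p$ is profinite. So as $m\to\infty$, the number $\delta_j^{\,m!}$ tends to $1$ for $j\in J$ and to $0$ for $j\notin J$. Choose $\zeta_m$ with $n(\zeta_m)=m!$. Since the values $F_j[\zeta_m]$ are bounded, $\sum_{j\in J}F_j[\zeta_m]\to0$. Now apply Lemma \ref{weier}.
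\end{proof}

The next lemma is needed only for the upper bound in Theorem \ref{main}.

\begin{lem}\label{interp}
For every $u\in\Z_p^\times$ there is $G\in\Z_p[[T]]$ with $G(0)=1$ and $G[\zeta]\in u^{n(\zeta)}\Z[\zeta]$ for all $\zeta\in Z$.
\end{lem}

\begin{proof}
For $n\geq2$ put $\omega_n=(1+T)^{p^{n-2}}-1$. Starting from $G_1=1$, we construct polynomials $G_n=G_{n-1}+\omega_nh_n$ with $h_n\in\Z_p[T]$. Fix $\zeta$ with $n(\zeta)=n$. As $\omega_n[\zeta]\neq0$, the set
\[
G_{n-1}[\zeta]+\omega_n[\zeta]\,\Z_p[\zeta]
\]
is open in $\Z_p[\zeta]$. It therefore meets the dense subset $u^n\Z[\zeta]$, and we can choose $h_n$ with $G_n[\zeta]\in u^n\Z[\zeta]$. Conjugating over $\Q_p$ gives the same property for every root of unity of the same order.

The $\omega_n$ tend to $0$ in the $(p,T)$-adic topology, so the $G_n$ converge to some $G\in\Z_p[[T]]$. Each $\omega_m$ vanishes at $T=0$, and $\omega_m[\zeta]=0$ for $m>n(\zeta)$. Hence $G(0)=1$ and $G[\zeta]=G_{n(\zeta)}[\zeta]$.
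\end{proof}

\section{Slopes of arithmetic power series}

A nonzero series $F\in\Lambda$ is called \emph{arithmetic} if $F[\zeta]\in\Qb$ for all $\zeta\in Z$, and if for each $\sigma\in G_\Q$ there are $F^\sigma\in\Lambda$ and $\delta_\sigma\in\Qb^\times$ such that
\begin{equation}\label{arith}
\sigma\big(F[\zeta]\big)=\delta_\sigma^{\,n(\zeta)}\,F^\sigma[\sigma\zeta]\qquad\text{for all }\zeta\in Z .
\end{equation}
Its \emph{slope} is the function $w_F:G_\Q\to\Q$ given by $w_F(\sigma)=-v(\delta_\sigma)$. The series $F^\sigma$ is nonzero, so Lemma \ref{weier} gives
\[
w_F(\sigma)=-\lim_{n(\zeta)\to\infty}\frac{v\big(\sigma(F[\zeta])\big)}{n(\zeta)} .
\]
Thus $w_F$ does not depend on the choices in \eqref{arith}. A product of arithmetic series is arithmetic, and $w_{FG}=w_F+w_G$.

Every nonzero $F\in A$ is arithmetic of slope $0$. Indeed, $p$ is totally ramified in $\Q(\zeta)$, so the restriction of $\sigma$ to $\Q(\zeta)$ extends to a continuous automorphism of $\Q_p(\zeta)$ over $\Q_p$. This gives $\sigma(F[\zeta])=F[\sigma\zeta]$.

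\begin{proof}[Proof of Theorem \ref{slopes}]
Take a nontrivial relation $\sum_jc_jF_j=0$ and expand the $c_j$ in a basis of $\C_p$ over $\Qb$. Since the numbers $F_j[\zeta]$ are algebraic, each coordinate gives a $\Qb$-linear combination of the $F_j$ that vanishes on $Z$. That combination is zero by Lemma \ref{weier}. So we may assume that the $c_j$ lie in $\Qb$. By minimality they are all nonzero.

Fix $\sigma\in G_\Q$, and let $\delta_j$ and $F_j^\sigma$ be attached to $F_j$ by \eqref{arith}. Evaluating the relation at $\zeta$ and applying $\sigma$ gives
\[
\sum_{j=1}^s\delta_j^{\,n(\zeta)}\sigma(c_j)\,F_j^\sigma[\sigma\zeta]=0\qquad(\zeta\in Z).
\]
The map $\zeta\mapsto\sigma\zeta$ permutes $Z$ and preserves $n(\zeta)$. Let $J$ be the set of $j$ for which $w_{F_j}(\sigma)$ is maximal. By Lemma \ref{top},
\[
\sum_{j\in J}\sigma(c_j)F_j^\sigma=0 .
\]
Evaluate this identity at $\sigma\zeta$, where all its terms are algebraic, and apply $\sigma^{-1}$. By \eqref{arith} we obtain
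\[
\sum_{j\in J}\big(\sigma^{-1}\delta_j\big)^{-n(\zeta)}c_jF_j[\zeta]=0\qquad(\zeta\in Z).
\]
A second application of Lemma \ref{top} gives $\sum_{j\in J'}c_jF_j=0$ for a nonempty subset $J'\subseteq J$. By minimality $J'=\{1,\dots,s\}$, and hence $J=\{1,\dots,s\}$. So the numbers $w_{F_j}(\sigma)$ are all equal, and this holds for every $\sigma$.
\end{proof}

\begin{lem}\label{crit}
Arithmetic series $F_1,\dots,F_r$ whose slopes are linearly independent over $\Q$ are algebraically independent over $\K$.
\end{lem}

\begin{proof}
The field $\K$ is the fraction field of the $\C_p$-span of $A$. Choose a basis $B\subset A$ of this span. After clearing denominators, an algebraic relation over $\K$ becomes a $\C_p$-linear dependence in the family
\[
b\,F_1^{m_1}\cdots F_r^{m_r}\qquad(b\in B,\ m\in\Z_{\geq0}^r).
\]
These series are arithmetic, with slopes $\sum_im_iw_{F_i}$. Choose a minimal dependent subfamily. By Theorem \ref{slopes} its members have the same slope, and hence the same exponent $m$. Cancelling the common monomial in the integral domain $\C_p[[T]]$ leaves a linear dependence among elements of $B$, which is impossible.
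\end{proof}

\section{$p$-adic $L$-functions of newforms}

Let $f$ be a totally ordinary newform of weight $k\geq2$ and character $\varepsilon$. Then $\alpha=\alpha(f)$ is the root of
\[
X^2-a_p(f)X+\varepsilon(p)p^{k-1}
\]
with $v(\alpha)=0$. Every Galois conjugate $f^\sigma$ is again totally ordinary. For $x\in\Q$ put
\[
[x]_f^\pm=\frac{\pi}{\Omega_f^\pm}\int_0^\infty\big(f(x+iy)\pm f(-x+iy)\big)\,dy .
\]
We use three known facts.

First, by Shimura \cite{Shi}, the periods of $f$ and of its conjugates can be chosen so that
\begin{equation}\label{shimura}
[x]_f^\pm\in\Qb,\qquad \sigma\big([x]_f^\pm\big)=[x]_{f^\sigma}^\pm\quad(\sigma\in G_\Q).
\end{equation}

Second, let $\psi$ be a character modulo $p$ and take the sign $\pm$ to be $\psi(-1)$. There is a series $L_p(f,\psi)=L_p(f,\psi,T)\in\Lambda$ with the following interpolation property \cite[Chapter I]{MTT}. For $\zeta\in Z$, $n=n(\zeta)$ and $\xi=\psi\chi_\zeta$,
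\begin{equation}\label{mtt}
L_p(f,\psi)[\zeta]=\alpha^{-n}\sum_{a\bmod p^n}\xi(a)\,[a/p^n]_f^\pm
=\alpha^{-n}\,\tau(\xi)\,\frac{L(f,\bar\xi,1)}{\Omega_f^\pm},
\end{equation}
where $\tau(\xi)$ is the Gauss sum.

Third, $L(f,\bar\xi,1)\neq0$ for all but finitely many $\xi$ of $p$-power conductor. For $k=2$ this is Rohrlich's theorem. For $k\geq3$ it follows from the functional equation and the non-vanishing in $\mathrm{Re}(s)\geq(k+1)/2$. Both non-vanishing results are stated in \cite[Theorem 13.5]{Kat}. In particular $L_p(f,\psi)\ne0$.

\begin{lem}\label{slopeL}
The series $L_p(f,\psi)$ is arithmetic, and its slope is $\sigma\mapsto v(\sigma\alpha(f))$.
\end{lem}

\begin{proof}
We have $\sigma\circ\chi_\zeta=\chi_{\sigma\zeta}$, and $\sigma\circ\psi$ has the same parity as $\psi$. So \eqref{shimura} and \eqref{mtt} give
\[
\sigma\big(L_p(f,\psi)[\zeta]\big)=\left(\frac{\alpha(f^\sigma)}{\sigma\alpha(f)}\right)^{n(\zeta)}L_p(f^\sigma,\sigma\circ\psi)[\sigma\zeta].
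\]
It remains to note that $v(\alpha(f^\sigma))=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{forms}]
Put $\alpha_i=\alpha(f_i)$. By Lemmas \ref{crit} and \ref{slopeL}, it is enough to show that the functions $\sigma\mapsto v(\sigma\alpha_i)$ are linearly independent over $\Q$. Suppose that $\sum_im_iv(\sigma\alpha_i)=0$ for all $\sigma$, with $m_i\in\Z$, and put $\gamma=\prod_i\alpha_i^{m_i}$.

Then $\gamma$ is a unit at every prime above $p$. Each $\alpha_i$ is an algebraic integer dividing a power of $p$, so $\gamma$ is a unit at all other primes as well. By Deligne's theorem \cite{Del}, every complex conjugate of $\alpha_i$ has absolute value $p^{(k_i-1)/2}$, where $k_i$ is the weight of $f_i$. Hence all conjugates of $\gamma$ have the same absolute value. Since $\gamma$ has norm $\pm1$, that absolute value is $1$. By Kronecker's theorem $\gamma$ is a root of unity, and multiplicative independence forces all the $m_i$ to vanish.
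\end{proof}

\section{Independence for elliptic curves}

Let $E/\Q$ have good ordinary reduction at $p$. The attached newform $f_E$ has rational coefficients, so it is totally ordinary. We put $L_p(E)=L_p(f_E,\mathbf 1)$, which lies in $\Q\otimes\Z_p[[T]]$. The unit root $\alpha\in\Z_p^\times$ generates the Frobenius field $K$, an imaginary quadratic field, and its conjugate is $p/\alpha$. If $\eta_K:G_\Q\to\{\pm1\}$ is the character of $K$, then by Lemma \ref{slopeL} every branch $L_p(f_E,\psi)$ has slope
\begin{equation}\label{ellslope}
w=\tfrac12(1-\eta_K).
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Distinct characters of $G_\Q$ are linearly independent. Hence the functions \eqref{ellslope} attached to distinct fields are linearly independent. Choosing one curve for each field and applying Lemma \ref{crit} gives the lower bound.

For the upper bound, suppose that $K_i=K_j$, and let $\alpha_i,\alpha_j$ be the unit roots. Both have norm $p$, so each generates one of the two primes of $K_i$ above $p$. Neither lies in the prime determined by $v$, so they generate the same prime. The number of units of $K_i$ divides $12$, and therefore $\alpha_i^{12}=\alpha_j^{12}$. Call this number $u$, and let $G$ be the series given by Lemma \ref{interp}.

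By \eqref{shimura} and \eqref{mtt}, the values of $G\,L_p(E_i)^{12}$ and $G\,L_p(E_j)^{12}$ at each $\zeta\in Z$ lie in $\Q(\zeta)$. After multiplication by a power of $p$, both series are nonzero elements of $A$. So $\big(L_p(E_j)/L_p(E_i)\big)^{12}\in\K$, and $L_p(E_j)$ is algebraic over $\K(L_p(E_i))$.
\end{proof}

For Corollary \ref{pair} we need the following case of the determination theorem in \cite{LR}.

\begin{thm*}[Luo--Ramakrishnan]
Let $E_1,E_2$ be elliptic curves over $\Q$ with good reduction at an odd prime $p$. Suppose that there are constants $B,C\in\C^\times$ such that $L(E_1,\chi,1)=B^nC\,L(E_2,\chi,1)$ for all characters $\chi$ of $p$-power order and conductor $p^n$, for all large $n$. Then $E_1$ and $E_2$ are isogenous over $\Q$.
\end{thm*}

\begin{proof}[Proof of Corollary \ref{pair}]
By Theorem \ref{main} we may assume that $K_1=K_2$. Then $L_p(E_1)$ and $L_p(E_2)$ have the same nonzero slope $w$, and $L_p(E_1)^aL_p(E_2)^b$ has slope $(a+b)w$. If these monomials are linearly dependent over $\C_p$, then Theorem \ref{slopes} provides a homogeneous relation. A binary form over $\C_p$ is a product of linear forms, so $L_p(E_1)=c\,L_p(E_2)$ for some $c\in\C_p^\times$.

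Evaluating at a $\zeta$ where $L_p(E_2)$ does not vanish shows that $c\in\Qb$. By \eqref{mtt}, the hypothesis of the theorem above holds with $B=\alpha_1/\alpha_2$ and $C=c\,\Omega^+_{f_{E_1}}/\Omega^+_{f_{E_2}}$. So the curves are isogenous, a contradiction.
\end{proof}

\section{Relations between complex $L$-values}

We first recall a divisibility property of Gauss sums. Let $\xi$ be primitive of conductor $p^n$ and put $m=\lfloor n/2\rfloor$. In the sum defining $\tau(\xi)$, group the terms as $a=b(1+p^{n-m}c)$ with $c$ modulo $p^m$. For fixed $b$, the summand is a root of unity times an additive character of $c$. Hence
\begin{equation}\label{gauss}
v(\tau(\xi))\geq\lfloor n/2\rfloor .
\end{equation}
We also use the functional equation. If $E$ has conductor $N$ prime to $p$ and root number $\epsilon$, then
\begin{equation}\label{fe}
L(E,\xi,1)=\epsilon\,\xi(N)\,p^{-n}\tau(\xi)^2\,L(E,\bar\xi,1).
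\end{equation}
Here $\chi_\zeta(N)=\zeta^{c(N)}$, where $c(N)=\log_pN/\log_p(1+p)\in\Z_p$.

\begin{lem}\label{finite}
Let $H_1,\dots,H_r\in\Lambda$ be algebraically independent over $\C_p$, with algebraic values on $Z$. For $\zeta\in Z$ let $u_1(\zeta),\dots,u_r(\zeta)\in\Qb\cap\Z_p^\times$ and $t(\zeta)\in\Qb^\times$, and suppose that $v(t(\zeta))\to\infty$ as $n(\zeta)\to\infty$. If $P\in\C[X_1,\dots,X_r]$ is nonzero, then only finitely many $\zeta\in Z$ satisfy
\begin{equation}\label{rel}
P\left(\frac{u_1(\zeta)H_1[\zeta]}{t(\zeta)},\dots,\frac{u_r(\zeta)H_r[\zeta]}{t(\zeta)}\right)=0 .
\end{equation}
\end{lem}

\begin{proof}
Suppose that \eqref{rel} holds for infinitely many $\zeta$. The arguments of $P$ are algebraic. Expanding the coefficients of $P$ in a basis of $\C$ over $\Qb$, we may therefore assume that they are algebraic, and read \eqref{rel} in $\C_p$.

Let $d$ be the degree of $P$ and $P_d$ its homogeneous part of degree $d$. Multiply \eqref{rel} by $t(\zeta)^d$. The numbers $u_i(\zeta)H_i[\zeta]$ are bounded and $t(\zeta)\to0$, so along the solutions
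\[
P_d\big(u_1(\zeta)H_1[\zeta],\dots,u_r(\zeta)H_r[\zeta]\big)\to0 .
\]
Pass to a subsequence on which each $u_i(\zeta)$ converges to some $u_i\in\Z_p^\times$. Along it, the values of $P_d(u_1H_1,\dots,u_rH_r)\in\Lambda$ tend to $0$. This series is zero by Lemma \ref{weier}, which contradicts algebraic independence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{values}]
There are finitely many characters $\psi$ modulo $p$, so we may fix one and take $\bar\chi=\xi=\psi\chi_\zeta$ with $\zeta\in Z$. Put $F_i=L_p(f_{E_i},\psi)$, and let $\alpha_i$, $\Omega_i$, $N_i$, $\epsilon_i$ be the corresponding unit root, period, conductor and root number. By \eqref{ellslope} and Lemma \ref{crit}, the $F_i$ are algebraically independent over $\K$. With $n=n(\zeta)$, formula \eqref{mtt} reads
\[
L(E_i,\chi,1)=\Omega_i\,\frac{\alpha_i^nF_i[\zeta]}{\tau(\xi)} .
\]
Absorb the constants $\Omega_i$ into $P$. The first assertion now follows from \eqref{gauss} and Lemma \ref{finite}, with $H_i=F_i$, $u_i(\zeta)=\alpha_i^n$ and $t(\zeta)=\tau(\xi)$.

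For the second assertion, the product of $P(\pm X_1,\dots,\pm X_r)$ over all choices of signs has the form $Q(X_1^2,\dots,X_r^2)$ with $Q\ne0$. It is enough to show that $Q$ vanishes at $(|L(E_i,\chi,1)|^2)_i$ only finitely often. By \eqref{fe},
\[
|L(E_i,\chi,1)|^2=L(E_i,\xi,1)L(E_i,\bar\xi,1)=\epsilon_i\,\psi(N_i)\,\Omega_i^2\,\frac{\alpha_i^{2n}H_i[\zeta]}{p^n},
\qquad H_i=(1+T)^{c(N_i)}F_i^2 .
\]
Since $(1+T)^{c(N_i)}\in\K$, these $H_i$ are algebraically independent over $\C_p$. Absorb the constants into $Q$ and apply Lemma \ref{finite} with $u_i(\zeta)=\alpha_i^{2n}$ and $t(\zeta)=p^n$.
\end{proof}

\begin{remark}
By Theorem \ref{main}, two curves with the same Frobenius field have $p$-adic $L$-functions that are algebraically dependent over $\K$. Slopes therefore cannot settle independence over $\C_p$ or $\C_p(T)$ for an arbitrary family of non-isogenous curves, and we leave that question open.

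The functional equation gives a partial result with no condition on the Frobenius fields. Let $\iota$ be the automorphism of $\C_p((T))$ with $\iota(1+T)=(1+T)^{-1}$. By \eqref{mtt} and \eqref{fe},
\[
\iota L_p(E_i)=\epsilon_i\,(1+T)^{c(N_i)}L_p(E_i).
\]
Put $M=\C_p(L_p(E_1),\dots,L_p(E_r))$. The compositum of $M$ and $\iota M$ contains every $(1+T)^{c(N_i)}$. The series $(1+T)^c$ with distinct $c$ are linearly independent. So if $N_1,\dots,N_r$ generate a multiplicative group of rank $\rho$, the compositum has transcendence degree at least $\rho$ over $\C_p$. Hence $M$ has transcendence degree at least $\rho/2$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AR} B. Angl\`es and G. Ranieri, \emph{On the linear independence of $p$-adic $L$-functions modulo $p$}, arXiv:0903.4350.

\bibitem{BBMM} V. Blomer, A. Burungale, Ph. Michel and J.-H. Min, \emph{Generation of Hecke fields by squares of cyclotomic twists of modular $L$-values}, preprint (2025).

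\bibitem{BFKMMS} V. Blomer, \'E. Fouvry, E. Kowalski, Ph. Michel, D. Mili\'cevi\'c and W. Sawin, \emph{The second moment theory of families of $L$-functions}, Mem. Amer. Math. Soc. 282 (2023).

\bibitem{Del} P. Deligne, \emph{La conjecture de Weil. I}, Publ. Math. IH\'ES 43 (1974).

\bibitem{Hid} H. Hida, \emph{Hecke fields of analytic families of modular forms}, J. Amer. Math. Soc. 24 (2011).

\bibitem{Kat} K. Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque 295 (2004).

\bibitem{KPR} M. Kulkarni, V. M. Patankar and C. S. Rajan, \emph{Locally potentially equivalent two dimensional Galois representations and Frobenius fields of elliptic curves}, J. Number Theory 164 (2016).

\bibitem{LR} W. Luo and D. Ramakrishnan, \emph{Determination of modular forms by twists of critical $L$-values}, Invent. Math. 130 (1997).

\bibitem{MTT} B. Mazur, J. Tate and J. Teitelbaum, \emph{On $p$-adic analogues of the conjectures of Birch and Swinnerton-Dyer}, Invent. Math. 84 (1986).

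\bibitem{PT} V. Pa\c{s}ol and G. C. \c{T}urca\c{s}, \emph{Central nonvanishing of Dirichlet twists and stabilization in cyclotomic towers}, arXiv:2612.41574.

\bibitem{PS} R. Pollack and G. Stevens, \emph{Overconvergent modular symbols and $p$-adic $L$-functions}, Ann. Sci. \'Ec. Norm. Sup\'er. 44 (2011).

\bibitem{Roh} D. Rohrlich, \emph{On $L$-functions of elliptic curves and cyclotomic towers}, Invent. Math. 75 (1984).

\bibitem{Ser} J.-P. Serre, \emph{Quelques applications du th\'eor\`eme de densit\'e de Chebotarev}, Publ. Math. IH\'ES 54 (1981).

\bibitem{Shi} G. Shimura, \emph{On the periods of modular forms}, Math. Ann. 229 (1977).

\bibitem{Was} L. Washington, \emph{Introduction to cyclotomic fields}, 2nd ed., Springer, 1997.

\bibitem{Yos} S. Yoshikawa, \emph{Independence of Hasse--Weil $L$-functions over rings of Dirichlet series}, arXiv:2611.12541.

\end{thebibliography}

\end{document}
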